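\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheoremstyle{std}{7pt}{3pt}{\rm}{}{\scshape}{:}{0.5em}{}
\theoremstyle{std}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\II}{\mathrm{II}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}

\begin{document}
\title[The structure of defective varieties]{On defective varieties, cones and curves of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structure theorem for secant defective varieties of arbitrary dimension. For each $n$ there is a constant $c(n)$ such that the following holds. If the $r$-th secant variety of an $n$-fold is not a cone and $r\ge c(n)$, then it has the expected dimension and is identifiable, unless the $n$-fold is covered by curves of degree at most $c(n)$. A smooth exception with irreducible contact locus is swept out by a pencil of projections of the quadratic Veronese variety. As a consequence, we close the gap left by stationarity arguments for all invariant varieties in large irreducible modules which are not covered by such curves. We also obtain a criterion of Alexander--Hirschowitz type whose constants depend only on the dimension.
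\end{abstract}
\maketitle

\section{Introduction}
A count of parameters predicts the dimensions of secant varieties, and the prediction is usually correct. We ask what a variety must look like for the prediction to fail. We give an answer in every dimension, provided that the number of summands is large compared to the dimension.

Let $X$ be an irreducible complex affine cone of dimension $N=n+1$, which spans a vector space $V$. Its secant variety $\sigma_r(X)$ is the closure of the set of sums of $r$ elements of $X$. One calls $X$ \emph{$r$-defective} if $\dim\sigma_r(X)<\min\{rN,\dim V\}$, and \emph{$r$-identifiable} if a general point of $\sigma_r(X)$ is such a sum in only one way. The \emph{apex} of $\sigma_r(X)$ is the linear space $\{v\mid v+\sigma_r(X)=\sigma_r(X)\}$. We say that $\sigma_r(X)$ \emph{is a cone} if its apex is nonzero; this includes the case $\sigma_r(X)=V$. Cones are the elementary source of defectivity, since their dimension is computed after a linear projection. The following three problems ask what else can happen.

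\medskip\noindent
\textbf{The classification of defective varieties} goes back to Palatini, Scorza and Terracini. For all $r$, it is known for surfaces \cite{Ter,CC02} and threefolds \cite{CC05}. We know of no structure theorem for higher secant varieties which covers all varieties of any larger dimension.

\medskip\noindent
\textbf{The gap for invariant varieties.} Suppose that $X$ is invariant in an irreducible $G$-module $V$. Blomenhofer and Casarotti \cite{BC23,BC25} show that $\sigma_r(X)$ has the expected dimension if $r$ has distance at least $N$ from $\dim V/N$. They point out that no result valid for all varieties can remove this gap. It remains to say for which varieties it is really there.

\medskip\noindent
\textbf{Interpolation at double points.} Alexander and Hirschowitz \cite{AH00} proved that high powers of an ample line bundle give nondefective embeddings. Their threshold depends on the variety. One would like a criterion which depends only on the dimension.

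\subsection{Results and techniques}
Our main result is the following.

\begin{theorem}\label{thm:main}
For every $n$ there is an integer $c(n)$ with the following property. Let $\dim\P(X)=n$ and $r\ge c(n)$, and assume that $\sigma_r(X)$ is not a cone. Then at least one of the following holds.
\begin{enumerate}
\item For all $s\le r$, we have $\dim\sigma_s(X)=sN$ and $X$ is $s$-identifiable.
\item $\P(X)$ is covered by curves of degree at most $c(n)$.
\end{enumerate}
\end{theorem}

We assume nothing about singularities, linear normality or symmetry. If (1) fails at $r$, then the span of $r$ general tangent spaces touches $\P(X)$ along a \emph{contact locus} of positive dimension, which is either irreducible or has $r$ components. In the first case we can say much more.

\begin{theorem}\label{thm:pencil}
In the situation of Theorem \ref{thm:main}, assume that $\P(X)$ is smooth and that the contact locus of $r$ general points is irreducible. Then there is a rational map from $\P(X)$ to a curve, whose general fibre is a linear projection of the Veronese variety $v_2(\P^{n-1})$.
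\end{theorem}

This is the structure of Terracini's defective surfaces, the quadratic Veronese embeddings of rational normal scrolls, which carry a pencil of conics.

The proofs study the projection of $X$ from all but boundedly many of the $r$ tangent spaces. We first determine the partial apices of \cite{BC25} exactly. This gives equations of bounded degree for the projected contact loci. We then show that a variety which has bounded degree after such projections contains many divisors of bounded degree, and we use them to produce the curves.

The constant $c(n)$ comes from boundedness arguments, and we have not computed it. In particular, we obtain nothing new for families of growing dimension or for varieties covered by lines, such as Grassmannians and Segre varieties.

\subsection{Organisation of the paper}
Section \ref{sec:prelim} collects facts on contact loci. In Section \ref{sec:stat}, we compute the partial apices and bound the degree of projected contact loci. Section \ref{sec:proj} contains the projection lemma. Both theorems are proved in Section \ref{sec:main}. Section \ref{sec:app} treats invariant varieties, abelian varieties and interpolation, and shows by examples that the hypotheses are needed.

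\subsection{Related work}
The stationarity argument is due to \AA dlandsvik \cite{Ad} and Nenashev \cite{Nen}. We use it in the form developed in \cite{BC23,BC25}, where partial apices were introduced. Tangential projections and contact loci are the classical tools of the subject. We follow Chiantini and Ciliberto \cite{CC02,CC10}, and Lemma \ref{lem:contact} and the birationality argument in Section \ref{sec:main} are essentially theirs. The scheme in Proposition \ref{prop:degree} is a higher order version of the focal scheme of a family of linear spaces, compare \cite{CS}.

Beyond dimension three, classifications are known for the first secant variety of fourfolds \cite{CCR} and for extremal classes \cite{Zak,Ad,CC10}. For particular families there are complete answers, notably \cite{AH95,ABGO}. General implications from nondefectivity to identifiability are proved in \cite{CM}.

\section{Preliminaries}\label{sec:prelim}
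Degrees, curves and divisors refer to projective varieties. Spans are vector spaces, and their dimensions are counted as such. A variety is \emph{covered} by subvarieties of some kind if its general point lies on one of them. A quantity is \emph{bounded} if it is at most a function of $n$, and \emph{large} if it exceeds a suitable function of $n$.

We write $O^m_yW$ for the $m$-th osculating space to the cone over a variety $W$ at a smooth point $y$. Its dimension is at most $\binom{m+\dim W}{m}$. At a general point, these spaces increase strictly with $m$ until they reach the span of $W$. The second fundamental form of $X$ is denoted by $\II$. We also use the trisecant lemma \cite{CC02}: if $s\le\dim V-N$, then the span of $s$ general points of $\P(X)$ contains no further point of $\P(X)$.

\subsection{Generic points and partial apices}
Let $K\subset\C$ be a countable algebraically closed field of definition of $X$, and let $x=(x_1,\dots,x_r)\in X^r$ be generic over $K$. Write $[r]=\{1,\dots,r\}$. For $S\subseteq[r]$, let $K_S$ be the algebraic closure of $K(x_i\mid i\in S)$. Then $K_S\cap K_{S'}=K_{S\cap S'}$. Every permutation of the $x_i$ is induced by an automorphism of $\C$ over $K$. This is what we mean by \emph{symmetry}. For $J\subseteq[r]$, put
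\[
T_i=T_{x_i}X,\qquad T=T(x)=T_1+\dots+T_r,\qquad C_J=\sum_{i\notin J}T_i .
\]
By Terracini's lemma, $\dim\sigma_r(X)=\dim T$.

\begin{defi}
The \emph{partial apex} $A_J$ is the intersection of the spaces $T(x')$, over all generic $x'$ which agree with $x$ outside of $J$. Equivalently, it is the largest subspace of $T$ defined over $K_{[r]\setminus J}$.
\end{defi}
Clearly $C_J\subseteq A_J$. The space $A_{[r]}$ is the apex of $\sigma_r(X)$, see \cite[Prop.~2.2]{BC23}.

\subsection{Contact loci}
Assume $T\ne V$. Near $x$, the annihilators $T(x')^\perp$ form a vector bundle on $X^r$. For a local section $\varphi$, a tangent vector $b=(b_1,\dots,b_r)$ and $w\in T_i$, differentiation gives
\begin{equation}\label{eq:diff}
(\partial_b\varphi)(w)=-\varphi(\II(b_i,w)).
\end{equation}
Let $D_i$ be the space of $w\in T_i$ for which \eqref{eq:diff} vanishes for all $b$ and $\varphi$. It contains $x_i$. Put $g=\dim D_i$ and $\Pi=D_1+\dots+D_r$. Let $\Gamma_i$ be the component through $x_i$ of the closure of $\{y\in X_{\rm reg}\mid T_yX\subseteq T\}$. The \emph{contact locus} is $\Gamma_1\cup\dots\cup\Gamma_r$.

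\begin{lemma}\label{lem:contact}
\begin{enumerate}
\item Let $w_i\in T_i$. The vector $w_1+\dots+w_r$ is killed by all $\partial_b\varphi$, with $b$ tangent to the factors in $J$, if and only if $w_i\in D_i$ for all $i\in J$. In particular, $\Pi\cap C_J=\sum_{i\notin J}D_i$, and $(\Pi+C_J)\cap T_j=D_j$ for $j\in J$.
\item Near $x$, the map $x'\mapsto T(x')$ is a submersion onto a manifold. Its fibre through $x$ is $\Gamma_1\times\dots\times\Gamma_r$, and $\Pi$ is constant on its fibres. We have $T_{x_i}\Gamma_i=D_i$ and $\Gamma_i\subseteq\Pi$. The $\Gamma_i$ are all equal or pairwise distinct.
\item If $g=1$, then $\dim\sigma_r(X)=rN$ and $X$ is $r$-identifiable.
\end{enumerate}
\end{lemma}
\begin{proof}
Compare \cite[Prop.~3.9]{CC10}. Part (1) follows from \eqref{eq:diff}.

The map in (2) has constant rank near the generic point $x$, and its differential has kernel $\bigoplus D_i$. A nearby tuple $y$ lies in the fibre of $x$ if and only if $T_{y_i}X\subseteq T$ for all $i$. By (1), $\Pi$ is the common kernel of the homomorphisms $T\to V/T$ tangent to the image. So it depends only on $T$, and it contains all such $y_i$. The last claim holds by symmetry.

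If $g=1$, then by (1) a linear relation among the $T_i$ is a relation among the $x_i$. These are independent, as $T\neq V$. So $\dim T=rN$. Any other decomposition $y$ of $\sum x_i$ is then generic and has the same $T$ and $\Pi$. Hence $y_i\in\Pi=\langle x_1,\dots,x_r\rangle$, and the trisecant lemma applies.
\end{proof}

\subsection{Covering families}
Consider one of the following classes of subvarieties: curves of degree at most $e$; such curves with span of dimension at most $m$; or $(w-1)$-dimensional linear projections of $v_2(\P^{w-1})$.

\begin{lemma}\label{lem:many}
Let $Y$ be irreducible of dimension $w$ and degree at most $d$. If $Y$ is not covered by members of the class, then the number of its prime divisors which are so covered is bounded in terms of $w$, $d$ and the class.
\end{lemma}
\begin{proof}
The varieties $Y$ lie in $\P^{d+w}$ and form a bounded family. The pairs $(Y,y)$ such that $y$ lies on a member of the class inside $Y$ form a constructible set. The closures of the fibres of a constructible set have boundedly many components.
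\end{proof}

\begin{lemma}\label{lem:lift}
Let $\pi$ be a linear projection which is injective on $O^m_yW$ for general $y\in W$. Suppose that $\pi(W)$ is covered by a family of subvarieties with spans of dimension at most $m$. Then $W$ is covered by subvarieties which are projectively equivalent to members of this family.
\end{lemma}
\begin{proof}
Let $Z$ be a general member, and let $\tilde Z$ be a component of its preimage through a general point $y$, which we may take to be general on $\tilde Z$ as well. The space $O^m_y\tilde Z$ injects into the span of $Z$, so it has dimension at most $m$. It is therefore the span of $\tilde Z$, and $\pi$ maps $\tilde Z$ isomorphically onto $Z$.
\end{proof}

\section{Stationarity and the degree of contact loci}\label{sec:stat}
We begin with two forms of the stationarity argument.

\begin{lemma}\label{lem:linear}
Let $(E_i)_{i\in I}$ be linearly independent subspaces of $V$. Let $U$ be a subspace such that the dimension of $U\cap\sum_{i\notin J}E_i$ depends only on $|J|$. Then this intersection is zero for $|J|\ge\dim U$.
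\end{lemma}
\begin{proof}
If the dimension is the same for $|J|$ and $|J|+1$, then the intersection lies in $\sum_{i\notin J\cup\{k\}}E_i$ for every $k\notin J$, so it is zero. Hence the dimension drops at each step until it vanishes.
\end{proof}

\begin{lemma}[Stationarity Lemma]\label{lem:stat}
Assume that $\sigma_r(X)$ is not a cone. Let $U$ be a subspace defined over $K_S$. Then $U\cap A_J=0$ whenever $J\supseteq S$ and $|J|\ge|S|+\dim U$.
\end{lemma}
\begin{proof}
By symmetry, $\dim U\cap A_J$ depends only on $|J|$. Suppose it is the same for $|J|$ and $|J|+1$. Then $U\cap A_J=U\cap A_{J\cup\{k\}}$ for all $k\notin J$. This space does not involve $x_k$ for any $k\notin S$, so it is defined over $K_S$. It thus lies in all conjugates of $A_J$ over $K_S$. As $A_J$ is defined over $K_{[r]\setminus J}$ and $S\subseteq J$, these are all of its conjugates over $K$. Their intersection is $A_{[r]}=0$.
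\end{proof}

Put $s_0=N+2N^2$. The next result says that the partial apices are as small as they can be.

\begin{prop}\label{prop:apex}
Assume that $\sigma_r(X)$ is not a cone. If $|J|\ge N$, then the $T_i$ with $i\notin J$ are linearly independent. If $|J|\ge s_0$, then $A_J=C_J$.
\end{prop}
\begin{proof}
Let $|J|=s\ge N$ and $k\notin J$. Lemma \ref{lem:stat} with $U=T_k$ gives
\begin{equation}\label{eq:sum}
A_J\supseteq A_{J\cup\{k\}}\oplus T_k .
\end{equation}
This proves the first claim. It also shows that $\lambda_s=\dim A_J-(r-s)N$ is nonnegative and nonincreasing for $s\ge N$. Since $\lambda_N\le N^2$, it suffices to prove that $\lambda_s=\lambda_{s+2}$ implies $\lambda_s=0$.

If $\lambda_s=\lambda_{s+2}$, then \eqref{eq:sum} is an equality at the levels $s$ and $s+1$. Hence $A_{J\cup\{k\}}\cap A_{J\cup\{l\}}=A_{J\cup\{k,l\}}$ for distinct $k,l\notin J$. The space $A=\bigcap_{k\notin J}A_{J\cup\{k\}}$ is cut out in $A_J$ by $(r-s)N$ conditions, so $\dim A\ge\lambda_s$. For each $k\notin J$ we have $A=\bigcap_{l\ne k}A_{J\cup\{k,l\}}$, which does not involve $x_k$. So $A$ is defined over $K$, and $A\subseteq A_{[r]}=0$.
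\end{proof}

We now find equations for the contact loci. A point of $\Gamma_i$ remains in $\Pi(x')$ for unusually many $x'$, and we express this to a bounded order.

\begin{prop}\label{prop:degree}
Let $T\ne V$ and $j\in J\subseteq[r]$, and assume $A_{J\setminus\{j\}}=C_J\oplus T_j$. Then there is a subscheme $\Gamma^+$ of $(\Pi+C_J)/C_J$ such that:
\begin{enumerate}
\item $\Gamma^+$ is defined by forms of degree at most $e(|J|)$;
\item $\Gamma^+$ contains the images of all $\Gamma_i$, $i\in[r]$;
\item $\Gamma^+$ is smooth of dimension $g$ at the image of $x_j$.
\end{enumerate}
Consequently, the image of $\Gamma_j$ is the only component of $\Gamma^+$ through this point, and its degree is at most $d(|J|)$. The functions $e$ and $d$ depend only on $N$.
\end{prop}
By Proposition \ref{prop:apex}, the hypothesis holds if $\sigma_r(X)$ is not a cone and $|J|>s_0$.
\begin{proof}
\textbf{Step 1:} For a constant vector $y\in V$, let $\fa(y)$ be the ideal in the analytic local ring of $X^r$ at $x$ generated by the functions $\psi(y)$. Here $\psi$ runs over the local sections of the bundle $\Pi(x')^\perp$. We claim that for $y\in\Gamma_i$ near $x_i$, this is the ideal of a smooth germ of codimension $N-g$.

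The ideal vanishes at all $x'$ with $y\in\Gamma_i(x')$. By Lemma \ref{lem:contact}(2), these $x'$ form the union of the fibres of $T$ which meet $\{x'_i=y\}$. This is a manifold of codimension $N-g$ through $x$. On the other hand, $\psi(x'_i)=0$ identically. So for $y=x_i$ the differential of $\psi(y)$ is $b\mapsto-\psi(b_i)$, and these differentials span a space of dimension $\dim T_i/D_i=N-g$. For nearby $y$ the dimension is at least as large. The claim follows.

\textbf{Step 2:} Freeze the points outside of $J$, and let $(\mathcal O,\fm)$ be the local ring of $X^J$ at $x$. By Lemma \ref{lem:contact}(1), the sections $\varphi$ of $T^\perp$ and their derivatives along $X^J$ span the bundle $(\Pi+C_J)^\perp$. Let $\mathcal P$ be its module of local sections. For $y\in\Pi+C_J$, let $\fb(y)=\{\psi(y)\mid\psi\in\mathcal P\}\subseteq\fm$. This ideal depends only on $y$ modulo $C_J$, and it lies in the restriction of $\fa(y)$.

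Write $a$ for the constant vector $x_j$. As in Step 1, the differentials of $\fb(a)$ span a space of dimension $N-g$. So $\fb(a)$ equals the restriction of $\fa(a)$. It is the ideal of a smooth germ of codimension $N-g$, which contains $\{x'_j=a\}$.

Put $m=|J|N$ and consider the maps
\[
\mu(y)\colon\mathcal P/\fm^{m+1}\mathcal P\to\mathcal O/\fm^{m+1},\qquad\psi\mapsto\psi(y).
\]
They depend linearly on $y$. Let $\rho$ be the rank of $\mu(a)$, and define $\Gamma^+$ by the minors of size $\rho+1$ of $\mu(y)$. As $\rho\le\binom{2m}{m}$, we get (1). An ideal of $\mathcal O/\fm^{m+1}$ generated by $N-g$ elements of $\fm$ has dimension at most $\rho$, because $\rho$ is the value for general elements. So Step 1 gives (2).

\textbf{Step 3:} A vector $v$ is tangent to $\Gamma^+$ at $a$ if and only if $\mu(v)$ maps the kernel of $\mu(a)$ into its image. Let $v$ be such a vector and let $\varphi$ be a section of $T^\perp$. The function $\varphi(a)$ and its first derivatives lie in $\fb(a)$, which is the ideal of a smooth germ. Hence $\varphi(a)\in\fb(a)^2$. Write $\varphi(a)=\sum h_\nu\psi_\nu(a)$ with $h_\nu\in\fb(a)$ and $\psi_\nu\in\mathcal P$. Then $\varphi-\sum h_\nu\psi_\nu$ lies in the kernel of $\mu(a)$, and therefore
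\[
\varphi(v)\in\fb(a)+\fm^{m+1}.
\]
Restrict this to $\{x'_j=a\}=X^{J\setminus\{j\}}$. We see that $v$ is killed by all derivatives of order at most $m$ of sections of $T^\perp$ along $X^{J\setminus\{j\}}$.

At the generic point $x$, the spans of these derivatives increase strictly with the order until they reach $A_{J\setminus\{j\}}^\perp$. They lie between $T^\perp$ and $C_J^\perp$, whose dimensions differ by at most $m$. So order $m$ suffices, and
\[
v\in A_{J\setminus\{j\}}\cap(\Pi+C_J)=(C_J+T_j)\cap(\Pi+C_J)=C_J+D_j .
\]
The image of $\Gamma_j$ has dimension $g$, since $T_j\cap C_J=0$. This proves (3). The ambient space of $\Gamma^+$ has dimension at most $m$, so B\'ezout's theorem bounds the degree of each component.
\end{proof}

Let $X_J$ denote the closure of the image of $X$ in $V/C_J$.

\begin{cor}\label{cor:bounded}
Assume that $\sigma_r(X)$ is not a cone and that the contact locus is irreducible. If $|J|>s_0$, then $\P(X_J)$ has dimension $n$ and degree at most $d(|J|)^n$.
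\end{cor}
\begin{proof}
We may assume $1,2\in J$. The dimension is $n$ because $T_1\cap C_J=0$. Put $d=d(|J|)$. Consider a form of degree $t$, defined over $K_{([r]\setminus J)\cup\{1\}}$, which vanishes on $X_J$ to order greater than $td$ at the image of $x_1$. By Proposition \ref{prop:degree}, it vanishes on the image of $\Gamma_1$. This contains the image of $x_2$, which is a generic point of $X_J$ over that field. So the form vanishes on $X_J$. Hence the Hilbert function of $X_J$ is at most $\binom{td+n}{n}$.
\end{proof}

\section{The projection lemma}\label{sec:proj}
In this section we fix $w$, $N$ and a nondecreasing function $\Delta$. The words bounded and large refer to these data.

\begin{defi}
Let $W\subseteq\P(V)$ be irreducible of dimension $w\ge1$, and let $(E_i)_{i\in I}$ be linearly independent subspaces of dimension at most $N$. For $J\subseteq I$, let $\pi_J$ be the projection from $\sum_{i\notin J}E_i$, and let $W_J$ be the image of $W$. We call these data a \emph{projection system} if the following hold.
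\begin{itemize}
\item[(P1)] Every even permutation of $I$ is induced by a semilinear automorphism of $V$ which preserves $W$ and permutes the $E_i$.
\item[(P2)] Each map $W\dashrightarrow W_J$ is birational, and $\deg W_J\le\Delta(|J|)$.
\end{itemize}
The system is \emph{moving} if, in addition, the following holds.
\begin{itemize}
\item[(P3)] There are countable algebraically closed fields $F\subseteq F_i\subset\C$, such that $V$ and $W$ are defined over $F$ and $E_i$ is defined over $F_i$. For $k\ne l$, no nonzero vector of $\pi_{\{k,l\}}(E_k\oplus E_l)$ is defined over the algebraic closure $F^{kl}$ of the compositum of the $F_i$ with $i\ne k,l$.
\end{itemize}
\end{defi}
All three conditions persist if we discard boundedly many of the $E_i$ and shift $\Delta$ accordingly. By (P1) and Lemma \ref{lem:linear}, for general $y\in W$,
\begin{equation}\label{eq:osc}
\pi_J\text{ is injective on }O^m_yW\quad\text{if }|J|\ge\tbinom{m+w}{w}.
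\end{equation}

Let $L_J\subseteq V^*$ be the annihilator of $\sum_{i\notin J}E_i$, and write $L_k=L_{\{k\}}$. By independence, $L_J=L_\emptyset+\sum_{k\in J}L_k$. Let $\tilde W$ be the normalisation of $W_\emptyset$, with hyperplane class $H$. Linear forms on $V$ are rational sections of $H$. Let $Q_k$ be the smallest effective divisor such that $L_k$ consists of sections of $H+Q_k$.

On a common resolution of $W_\emptyset$ and $W_{\{k\}}$, let $M$ be the hyperplane class of $W_{\{k\}}$. Both $H$ and $M$ are nef, and $M-H$ is effective. Therefore
\begin{equation}\label{eq:poles}
(H+Q_k)\cdot H^{w-1}=M\cdot H^{w-1}\le M^w\le\Delta(1).
\end{equation}
In the same way, the polar divisor of $L_{J\cup\{k\}}$ on the normalisation of $W_J$ has degree at most $\Delta(|J|+1)$.

Let $Q$ be the minimum of the $Q_k$. A prime divisor of $\tilde W$ is \emph{private} for $k$ if it occurs in $Q_k$ and in no other $Q_l$.

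\begin{lemma}\label{lem:private}
Consider a projection system with $|I|$ large. Either $\deg W$ is bounded, or the following hold.
\begin{enumerate}
\item Each $k$ has a private divisor. Each component of $Q_k$ is private or occurs in $Q$. No private divisor lies over the singular locus of $W_\emptyset$.
\item Let $w\ge2$ and let $P$ be private for $k$. Its image $P_k$ in $\P(V/E_k)$, together with the images of the $E_i$ for $i\ne k$, is a projection system of dimension $w-1$ for the function $\Delta(\,\cdot+1)$. It is moving if the given system is.
\end{enumerate}
\end{lemma}
\begin{proof}
For a prime divisor $P$ and $a\ge1$, let $I(P,a)$ be the set of $i$ such that $P$ has multiplicity at least $a$ in $Q_i$. By \eqref{eq:poles}, each index lies in $I(P,a)$ for at most $\Delta(1)$ pairs $(P,a)$. By (P1), if one subset of size $t$ occurs as some $I(P,a)$, then all subsets of size $t$ do. For $2\le t<|I|$, each index lies in at least $|I|-1$ such subsets. Hence each nonempty $I(P,a)$ is a singleton or all of $I$.

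Suppose that $Q_k=Q$ for all $k$. Then all linear forms are sections of $H+Q$. By \eqref{eq:poles}, a nonzero section vanishes to order at most $\Delta(1)$ at a general point. So $W$ has a span of bounded dimension. By Lemma \ref{lem:linear}, $\pi_J$ is injective on this span for some bounded $|J|$, and $\deg W$ is bounded.

Otherwise, each $k$ has a prime divisor with larger multiplicity in $Q_k$ than in $Q$. No divisor has this property for two indices. Only boundedly many prime divisors occur in $Q$ or lie over the singular locus of $W_\emptyset$. If one of them had the property for some $k$, then by (P1) each index would have such a divisor, which is impossible for large $|I|$. This proves (1).

For (2), let $k\notin J$. The forms in $L_J$ are regular along $P$. So $\tilde W\dashrightarrow W_J$ is a morphism at the generic point of $P$. By (1), it is a local isomorphism there, and the image of $P$ maps birationally to a divisor of $W_\emptyset$. The image of $P$ in $W_J$ is a pole of $L_{J\cup\{k\}}$, so its degree is at most $\Delta(|J|+1)$. This gives (P2).

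The automorphisms in (P1) which fix $k$ permute its boundedly many private divisors. The stabiliser of $P$ thus induces a subgroup of bounded index in the alternating group on $I\setminus\{k\}$. For large $|I|$, this is the whole group. This gives (P1).

Finally, $P_k$ is one of the finitely many polar divisors of $V^*$ on $W_{I\setminus\{k\}}$, the projection of $W$ from $E_k$. So it is defined over $F_k$. We obtain (P3) upon replacing $F$ by $F_k$, and $F_i$ by the algebraic closure of $F_kF_i$.
\end{proof}

\begin{lemma}[Projection Lemma]\label{lem:proj}
In a moving projection system with $w\ge2$ and $|I|$ large, $W$ is covered by curves of bounded degree.
\end{lemma}
\begin{proof}
We use induction on $w$. After discarding boundedly many $E_i$, we may assume by \eqref{eq:osc} that $\pi_\emptyset$ is injective on $O^{2N}_yW$. If $\deg W$ is bounded, we take linear sections. Otherwise, choose $P_k$ for each $k$ as in Lemma \ref{lem:private}.

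\textbf{Case 1:} Each $P_k$ is covered by curves of bounded degree, say at most $e$. By induction, this is always the case if $w\ge3$. Choose $J$ of size $\binom{e+1+w}{w}$. The images of the $P_k$, for $k\notin J$, are distinct prime divisors of $W_J$, and each is covered by curves of degree at most $e$. Since $|I|$ is large, Lemma \ref{lem:many} shows that $W_J$ is covered by such curves. Their spans have dimension at most $e+1$. We conclude by \eqref{eq:osc} and Lemma \ref{lem:lift}.

\textbf{Case 2:} We have $w=2$, and the degree of some curve $P_k$ exceeds the bound of Lemma \ref{lem:private}. Let $P\subset\tilde W$ be the corresponding private divisor. We apply Lemma \ref{lem:private} to the curve $P_k$. It gives distinct points $o_l$, for $l\ne k$, on the normalisation of $P$, such that the restriction of $L_l$ to $P$ has a pole at $o_l$.

Fix a general $f\in L_k$. Its zero divisor, as a section of $H+Q_k$, has bounded degree and does not contain $P$. So only boundedly many of the $o_l$ lie over this divisor, over $Q$, or over the singular locus of $W_\emptyset$. Choose $l$ such that $o_l$ is none of these, and let $o\in\tilde W$ be its image. Trivialise $H$ near $o$. Then $1/f$ is regular and vanishes at $o$. Some element of $L_l$ is not regular at $o$, so a component $P'$ of $Q_l$ passes through $o$. As $o\notin Q$, the curve $P'$ is private for $l$.

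Resolve the map $\tilde W\dashrightarrow W_{\{k,l\}}$ near the smooth point $o$, and let $\Xi$ be the fibre over $o$. It is connected. The quotient of any element of $L_\emptyset$ by $f$ vanishes along $\Xi$, so $\Xi$ maps into $\P(E_k\oplus E_l)$. The proper transform of $P$ maps into $\P(E_k)$, because $L_l$ is regular along $P$ while $L_k$ has a pole. Likewise, that of $P'$ maps into $\P(E_l)$. Both meet $\Xi$, and these two linear spaces are disjoint. Hence the image of $\Xi$ contains a curve $R$.

The curve $R$ is a component of $W_{\{k,l\}}\cap\P(E_k\oplus E_l)$. So its degree is at most $\Delta(2)$ and its span has dimension at most $2N$. The surface $W_{\{k,l\}}$ is defined over $F^{kl}$. By (P3), $R$ has no point over this field, so it has infinitely many conjugates on the surface. By Lemma \ref{lem:many}, $W_{\{k,l\}}$ is covered by curves with the same bounds. Lemma \ref{lem:lift} with $m=2N$ finishes the proof.
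\end{proof}

\section{The structure theorems}\label{sec:main}
We start with the smooth case, which does not need Section \ref{sec:proj}. Throughout, $\sigma_r(X)$ is not a cone, so $\dim V>r$. If $g\ge2$, then $n\ge2$, because $\Gamma_i\subseteq T\neq V$.

\begin{proof}[Proof of Theorem \ref{thm:pencil}]
By Proposition \ref{prop:apex}, $T_1\cap T_2=0$, so the variety of secant lines of $\P(X)$ has dimension $2n+1$. For a smooth projective variety, the tangential variety either equals the secant variety or has dimension $2n$ \cite{FH}. Here the second alternative holds. This means that $\II(u,\cdot)$ is injective on $T_k/\C x_k$ for general $u$. So $u\mapsto\II(u,u)$ is a generically finite map from $\P^{n-1}$ to $\P(O^2_k/T_k)$, where $O^2_k=O^2_{x_k}X$.

Put $m=\binom{n+1}{2}$. Choose $J$ of bounded size, with $|J|>s_0$, such that Lemma \ref{lem:stat} gives
\[
O^m_{x_j}X\cap C_J=0\quad(j\in J),\qquad(O^2_k+O^2_l)\cap C_{J\cup\{k,l\}}=0\quad(k,l\notin J).
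\]
Allowing $k=l$, we get $O^2_k\cap C_J=T_k$ for $k\notin J$. The limits in $\P(X_J)$ of points approaching $x_k$ include the classes of all nonzero $\II(u,u)$. They sweep out a prime divisor $Z_k\subset\P(X_J)$, which is a projection of $v_2(\P^{n-1})$.

These divisors are distinct. Indeed, if $Z_k=Z_l$, then comparing spans gives $O^2_l\subseteq O^2_k+T_l$. The projection of $X$ from $O^2_k$ then has vanishing second fundamental form, so it is linear. This bounds $\dim V$, which is impossible for large $r$.

By Corollary \ref{cor:bounded}, $\P(X_J)$ has bounded degree. By Lemma \ref{lem:many}, it is covered by $(n-1)$-dimensional projections of $v_2(\P^{n-1})$. These have spans of dimension at most $m$. By Lemma \ref{lem:lift}, $\P(X)$ is covered by such divisors as well. Choose an irreducible one-parameter covering family $(Z_t)$ of them.

It remains to see that a general point lies on only one member. Suppose not. Then $m$ general points of a general $Z_t$ lie on further members $Z_{t_1},\dots,Z_{t_m}$. Each $t_i$ varies with its point, so $(t,t_1,\dots,t_m)$ is a general tuple. The $m$ points span $\langle Z_t\rangle$. Hence $Z_t$ lies in the span of $Z_{t_1},\dots,Z_{t_m}$ for general $t$. So $\dim V\le m^2$, a contradiction.
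\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $g=1$ for all $s\le r$, then (1) holds by Lemma \ref{lem:contact}(3). Otherwise, let $s$ be the least number of points for which $g\ge2$. It suffices to find a curve of bounded degree in $\P(X)$ through the generic point $x_1$.

\textbf{Step 1: reduction to $s=r$.} For $s$ points, the partial apex $A_{[s]\setminus\{1\}}$ is contained in the partial apex $A_{[r]\setminus\{1\}}$ for $r$ points. The latter equals $T_1$ by Proposition \ref{prop:apex}. So Proposition \ref{prop:degree} applies to $s$ points with $J=[s]$, and $\Gamma_1$ has degree at most $d(s)$. This settles the case where $s$ is bounded. If $s$ is large, we replace $r$ by $s$. Note that $\sigma_s(X)$ is not a cone either.

Put $J_0=[s_0+2]$ and $I=[r]\setminus J_0$.

\textbf{Step 2: the projection from $C_{J_0}$ is birational on $\P(X)$.} It is generically finite, since $T_1\cap C_{J_0}=0$. Let $y\in X$ have the same image as $x_1$. Then $T_yX\subseteq T_1+C_{J_0}$. Consider the configuration formed by $x_1$ and the $x_i$, $i\in I$. It has fewer than $r$ points, so it has $g=1$. The point $y$ depends algebraically on it. Differentiating $\varphi(y)=0$ shows that $y$ is killed by all $\partial_b\varphi$. By Lemma \ref{lem:contact}(1), $y$ lies in the span of the configuration. The trisecant lemma gives $y=x_1$.

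\textbf{Step 3: irreducible contact locus.} Take $W=\P(X)$ and $E_i=T_i$ for $i\in I$. These spaces are independent by Proposition \ref{prop:apex}. Condition (P1) holds by symmetry, and (P2) holds by Step 2 and Corollary \ref{cor:bounded}. For (P3), take $F=K$ and $F_i=K_{\{i\}}$. A vector as in (P3) comes from $A_{J_0\cup\{k,l\}}=C_{J_0\cup\{k,l\}}$, so it is zero. Lemma \ref{lem:proj} gives the curves.

From now on, the $\Gamma_i$ are pairwise distinct. If one of them has a nonzero apex, then all are covered by lines and we are done. So assume that their apices are zero. Let $F$ be the algebraic closure of the field of definition of $T$ over $K$. The $\Gamma_i$ are defined over $F$. By Lemma \ref{lem:contact}(2), $x$ is a generic point of $\prod\Gamma_i$ over $F$.

Take $W=\P(\Gamma_1)$ and $E_i=D_i$ for $i\in I$. By Lemma \ref{lem:contact}(1), $\pi_J$ agrees on $\Pi$ with the projection from $C_{J_0\cup J}$. So this is a projection system, by symmetry, Step 2 and Proposition \ref{prop:degree}.

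\textbf{Step 4: reducible contact locus with $g\ge3$.} By Lemma \ref{lem:proj}, it suffices to check (P3). Let $F_i$ be the algebraic closure of $F(x_i)$. Suppose that $v_k\in D_k$ and $v_l\in D_l$, and that $\pi_{\{k,l\}}(v_k+v_l)$ is defined over $F^{kl}$. Let $x_k'$ be a point of $\Gamma_k$ which is generic over all data so far, and let $D_k'$ be the tangent space there. Apply an automorphism which fixes $F^{kl}$ and $F_l$ and sends $x_k$ to $x'_k$. We obtain $v_k'\in D_k'$ with
\[
v_k-v_k'\in(D_k+D_k')\cap\sum_{i\in I\setminus\{k\}}D_i .
\]
The spaces $D_i$ with $i>N$ and $i\ne k$ are independent. Every permutation of them is induced by an automorphism fixing $x_k$ and $x_k'$. The sum above omits at least $2N$ of them. So Lemma \ref{lem:linear} gives $v_k=v_k'$. Then $v_k$ lies in the generic tangent space of $\Gamma_k$, and hence in its apex. Thus $v_k=0$, and likewise $v_l=0$.

\textbf{Step 5: reducible contact locus with $g=2$.} Now $W$ is a curve. If its degree is bounded, we are done. Otherwise, Lemma \ref{lem:private} gives a private point for some $k\in I$. Its image $y_1$ on $W$ lies on the line $\P(D_k)$. If $y_1$ were defined over $F$, it would lie in the apex of $\Gamma_k$. So $y_1$ is generic on $W$ over $F$, and it lies on no other $\P(\Gamma_l)$. By symmetry, the line $\P(D_k)$ contains $r-1$ distinct points $y_l\in\P(\Gamma_l)$, for $l\ne k$.

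Choose $J\ni k$ of bounded size, with $|J|>s_0$ and $O^2_{x_k}X\cap C_J=0$. Let $\Gamma^+$ be the scheme of Proposition \ref{prop:degree} for $j=k$. It contains the images of all $y_l$. For $r-1>e(|J|)$, it therefore contains the image of $D_k$. But the image of $\Gamma_k$ is the only component of $\Gamma^+$ through the image of $x_k$, so the two images agree. By Lemma \ref{lem:lift}, $\P(\Gamma_k)$ is a line. This contradicts our assumption on the apex.
\end{proof}

\section{Applications}\label{sec:app}
Write $c=c(n)$. We may assume that $c(n)\ge N$ and that $c$ is nondecreasing.

\subsection{Invariant varieties}
\begin{theorem}\label{thm:inv}
Let $X$ be $G$-invariant in an irreducible $G$-module $V$ with $\dim V>cN$. Assume that $\P(X)$ is not covered by curves of degree at most $c$. Then
\[
\dim\sigma_r(X)=\min\{rN,\dim V\}\quad\text{for all }r,
\]
and $X$ is $r$-identifiable whenever $rN<\dim V$. In particular, the generic rank is $\lceil\dim V/N\rceil$.
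\end{theorem}
\begin{proof}
Let $r$ be maximal with $\sigma_r(X)\ne V$. Then $r\ge c$. The apex of $\sigma_r(X)$ is a proper submodule, so it is zero. Apply Theorem \ref{thm:main}.
\end{proof}

The group $G$ is arbitrary, and it may act on $\P(X)$ through a finite quotient.

\begin{cor}
Let $L$ be a very ample line bundle on an abelian variety $A$ of dimension $n$, with $h^0(L)>Nc^n$. Assume that $A$ is simple, or that $L$ is a $d$-th power with $d>c$. Then the conclusions of Theorem \ref{thm:inv} hold for the embedding by $|L|$.
\end{cor}
\begin{proof}
The theta group of $L$ acts irreducibly on $H^0(L)$ and preserves the cone over $A$ \cite{Mum}. If $L$ is a $d$-th power, then all curves have degree at least $d$. If $A$ is simple, then every curve generates $A$, and a generating curve has degree at least $n\,h^0(L)^{1/n}>c$ by \cite{Deb}.
\end{proof}

\subsection{Interpolation at double points}
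Without a group, cones do occur. For sufficiently positive embeddings, they are detected by a slope. Put $\mu(X)=\dim V/\dim X$. By a \emph{collapse} of $X$ we mean the closure $X'$ of its image in a quotient $V'$ of $V$, such that $0<\dim X'<\dim X$.

\begin{theorem}\label{thm:slope}
Let $\dim V>cN$, and assume that $\P(X)$ is not covered by curves with spans of dimension at most $m=c+N^2+1$.
\begin{enumerate}
\item If every collapse has $\mu(X')\le\mu(X)-N$, then $X$ is not $r$-defective for any $r$.
\item If some collapse has $\mu(X')>\mu(X)+1$, then $X$ is $r$-defective for some $r$.
\end{enumerate}
\end{theorem}
For $n\ge2$, the hypotheses hold whenever $V^*$ separates $m$-jets at one smooth point. So they hold for the $d$-th Veronese re-embedding of every $n$-fold, for all $d\ge m$.
\begin{proof}
For (1), suppose that $X$ is $r$-defective. We may assume $r\ge c$, since a defect persists until the secant variety fills $V$. Let $\Lambda$ be the apex of $\sigma_r(X)$. Let $X'$ be the image of $X$ in $V'=V/\Lambda$, and put $N'=\dim X'$. Then $\sigma_r(X)$ is the preimage of $\sigma_r(X')$, and the latter is not a cone. Proposition \ref{prop:apex} gives
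\[
(r-N')N'\le\dim\sigma_r(X')<\dim V',\qquad\dim\Lambda+\dim\sigma_r(X')<rN .
\]
If $N'=N$, then $\dim\Lambda<N^2$. So $\P(X')$ is not covered by curves of degree at most $c$, as their preimages would have spans of dimension at most $m$. Theorem \ref{thm:main} gives $\dim\sigma_r(X')=rN$, a contradiction. Hence $X'$ is a collapse. Eliminating $r$ from the inequalities gives $\dim V<N\mu(X')+NN'$, so $\mu(X')>\mu(X)-N$.

For (2), choose an integer $r$ with $\mu(X)\le r<\mu(X')$. Then $rN\ge\dim V$. But $\sigma_r(X')\ne V'$, and so $\sigma_r(X)\ne V$.
\end{proof}

\subsection{Examples}
The first two examples are classical, see \cite{CC02,CC05}.

\medskip\noindent
\textbf{The curves occur for all large $r$.} Let $\P(X)$ be the quadratic Veronese embedding of a smooth rational normal scroll of dimension $n\ge2$ in $\P^r$. Then $\dim V=N(r+1)-\binom N2\le rN$. The square of the linear form through $r$ general points is singular at these points, and such squares span $V^*$. So $X$ is $r$-defective and $\sigma_r(X)$ is not a cone. The rulings give a pencil as in Theorem \ref{thm:pencil}.

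\medskip\noindent
\textbf{A lower bound on $r$ is needed.} By the same argument, the quadratic Veronese embedding of a smooth hypersurface of large degree in $\P^{n+1}$, $n\ge3$, is $N$-defective, and $\sigma_N(X)$ is not a cone. By adjunction, it is not covered by curves of bounded degree.

\medskip\noindent
\textbf{The curves may lie in the fibres over an arbitrary base.} Let $Y$ be any affine variety of positive dimension. Let $f\colon Y\to\C^{r-2}$ be a morphism whose image spans, and let $h$ be a Veronese embedding of $Y$ of sufficiently high degree. Let $X$ be the cone over the points
\[
(\beta^2,\ \beta\otimes f(\xi),\ h(\xi)),\qquad\beta\in\C^3,\ \xi\in Y .
\]
For $r$ general points $(\beta_j,\xi_j)$, there are two independent relations $\sum a_jf(\xi_j)=\sum b_jf(\xi_j)=0$. Put $u=\sum a_j\beta_j$ and $v=\sum b_j\beta_j$. The tangent vectors obtained by moving $\beta_j$ in the direction $a_jv-b_ju$ sum to zero.

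On the other hand, there are linear forms $\kappa\neq0$ and $\nu$ with $2\kappa(\beta_j)+\nu(f(\xi_j))=0$ for all $j$. For a suitable linear form $\eta$, the function $\kappa(\beta)^2+\kappa(\beta)\nu(f(\xi))+\eta(h(\xi))$ is singular at all $r$ points. These functions span $V^*$ as the points and $\eta$ vary. So $X$ is $r$-defective and $\sigma_r(X)$ is not a cone, while $\P(X)$ is birational to $\P^3\times Y$.

\begin{remark}
In the first and third example, $\P(X)$ is covered by conics. We do not know whether the curves in Theorem \ref{thm:main} can always be chosen to be conics or lines, or even rational. By Theorem \ref{thm:pencil}, conics or lines suffice for smooth varieties with irreducible contact locus.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ABGO} H.~Abo, M.~C.~Brambilla, F.~Galuppi, A.~Oneto, \emph{Non-defectivity of Segre--Veronese varieties}, Proc. Amer. Math. Soc. Ser. B 11 (2024).
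\bibitem{Ad} B.~\AA dlandsvik, \emph{Varieties with an extremal number of degenerate higher secant varieties}, J. Reine Angew. Math. 392 (1988).
\bibitem{AH95} J.~Alexander, A.~Hirschowitz, \emph{Polynomial interpolation in several variables}, J. Algebraic Geom. 4 (1995).
\bibitem{AH00} J.~Alexander, A.~Hirschowitz, \emph{An asymptotic vanishing theorem for generic unions of multiple points}, Invent. Math. 140 (2000).
\bibitem{BC23} A.~Taveira Blomenhofer, A.~Casarotti, \emph{Nondefectivity of invariant secant varieties}, arXiv:2312.12335.
\bibitem{BC25} A.~Taveira Blomenhofer, A.~Casarotti, \emph{On defectivity of joins, reducible secants and Fr\"oberg's conjecture}, arXiv:2509.10443.
\bibitem{CM} A.~Casarotti, M.~Mella, \emph{From non defectivity to identifiability}, arXiv:1911.00780.
\bibitem{CC02} L.~Chiantini, C.~Ciliberto, \emph{Weakly defective varieties}, Trans. Amer. Math. Soc. 354 (2002).
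\bibitem{CC05} L.~Chiantini, C.~Ciliberto, \emph{On the classification of defective threefolds}, arXiv:math/0312518.
\bibitem{CC10} L.~Chiantini, C.~Ciliberto, \emph{On the dimension of secant varieties}, J. Eur. Math. Soc. 12 (2010).
\bibitem{CCR} L.~Chiantini, C.~Ciliberto, F.~Russo, \emph{On secant defective varieties, in particular of dimension 4}, arXiv:2011.01105.
\bibitem{CS} C.~Ciliberto, E.~Sernesi, \emph{Singularities of the theta divisor and congruences of planes}, J. Algebraic Geom. 1 (1992).
\bibitem{Deb} O.~Debarre, \emph{Degrees of curves in abelian varieties}, Bull. Soc. Math. France 122 (1994).
\bibitem{FH} W.~Fulton, J.~Hansen, \emph{A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. 110 (1979).
\bibitem{Mum} D.~Mumford, \emph{On the equations defining abelian varieties I}, Invent. Math. 1 (1966).
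\bibitem{Nen} G.~Nenashev, \emph{A note on Fr\"oberg's conjecture for forms of equal degrees}, C. R. Math. Acad. Sci. Paris 355 (2017).
\bibitem{Ter} A.~Terracini, \emph{Su due problemi, concernenti la determinazione di alcune classi di superficie, considerati da G.~Scorza e F.~Palatini}, Atti Soc. Natur. e Matem. Modena 6 (1921--22).
\bibitem{Zak} F.~L.~Zak, \emph{Tangents and secants of algebraic varieties}, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.
\end{thebibliography}
\end{document}
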